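# The rank and the bounded-rank subgroups of random groups at every density below 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let G be a random group on m generators in Gromov's model at density 0 < d < 1/2. We prove that, for each fixed n, asymptotically almost surely every n-generated subgroup of G is either free and quasiconvex or of index at most two. A cogrowth criterion decides which case occurs. It follows that the minimal number of generators of G is ⌈((2m−1)^{1−d}+1)/2⌉. For m = 2 we also find the exact density at which uniqueness of the Nielsen class of generating pairs fails.

## 1. Introduction

Fix m ≥ 2 and 0 < d < 1/2. Put F = F(a_1,…,a_m) and q = 2m−1. Let R_1,…,R_N, with N = ⌊q^{dℓ}⌋, be independent uniform cyclically reduced words of length ℓ. The random group is

$$G=\langle a_1,\dots,a_m\mid R_1,\dots,R_N\rangle ,$$

with quotient map π: F → G. "A.a.s." means with probability tending to 1 as ℓ → ∞. Let G⁺ be the image of the words of even length. It is a normal subgroup of index at most two.

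We determine the rank of G, that is, its minimal number of generators, and decide which of its subgroups of bounded rank are free. The general problem of non-free subgroups of random groups was raised by Gromov [G2, §1.9]. Ollivier [O2, I.3.c] asked how the subgroup theorems for few-relator groups extend to positive density.

### Previous results

- With a *fixed number* of relators, all (m−1)-generated subgroups are generically free (Arzhantseva–Ol'shanskii [AO]). Subgroups of bounded rank and infinite index are free and quasiconvex (Arzhantseva [A1, A2]). There is one Nielsen class of generating m-tuples (Kapovich–Schupp [KS1]), a fact used in Kapovich's recent rigidity theorem [K].
- Kapovich and Schupp [KS2] extended the freeness results to sufficiently small positive densities. Tsai [T1] proved that all (m−1)-generated subgroups are free when d < 1/(120m² ln 2m).
- Ollivier [O2] observed that the rank is less than m when d > 1 − log_q(2m−3).
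- Put d_k = min{1/2, 1 − log_q(2k−1)}. Tsai [T2] proved that a_1,…,a_k generate G when d > d_k. For d < d_k he proved freeness of the subgroups given by a rank-k Stallings graph with at most (d_k−d)ℓ/5 edges. Because of the length restriction, this gives no lower bound on the rank.
- Solutions in G of a *fixed* system of equations lift to F (Kharlampovich–Sklinos [KhS] for d < 1/16, Massalha [M] for d < 1/2). This does not bound the rank either, since the relations of a subgroup vary with ℓ.

To my knowledge, outside the small-density range it was not known whether the rank ever exceeds two.

### New results

For a finitely generated nontrivial subgroup J ≤ F, let ρ(J) be its exponential growth rate in the word metric of F, and put ρ(1) = 0. A *lift* of a homomorphism ψ: F_n → G is a homomorphism φ: F_n → F with πφ = ψ.

**Theorem 1.** Fix m ≥ 2, 0 < d < 1/2 and n ≥ 1. A.a.s. the following holds for every homomorphism ψ: F_n → G.

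(a) If every lift φ satisfies ρ(φ(F_n)) < q^{1−d}, then ψ(F_n) is free and quasiconvex.

(b) Otherwise ψ(F_n) contains G⁺.

There is no restriction on the lengths of the generators, and no density is exceptional.

**Corollary 2.** A.a.s. the rank of G is

$$r=\left\lceil \frac{(2m-1)^{1-d}+1}{2}\right\rceil ,$$

and every subgroup generated by fewer than r elements is free and quasiconvex.

In particular, within 0 < d < 1/2, the Arzhantseva–Ol'shanskii property holds exactly when d < 1 − log_q(2m−3). This closes the gap noted in [T1].

**Corollary 3.** (a) A.a.s. the number of Nielsen classes of generating n-tuples of G is at most a constant depending only on m, d and n.

(b) Let m = 2, let ρ_0 = 2.1303… be the real root of ρ³ − ρ² − ρ − 3, and put d_* = 1 − log_3 ρ_0 = 0.3115…. A.a.s. G has exactly one Nielsen class of generating pairs if d < d_*, and more than one if d ≥ d_*.

### Method

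We start from the idea of Thom's paper [Th], which belongs to the tradition of [AO]. A long arc of a Stallings graph that is crossed once can be eliminated. A long arc crossed twice forces an improbable repetition. The short part of the graph is controlled by a uniform cogrowth gap.

At high density repetitions are unavoidable, so we use an averaged form of this idea to reduce the area of van Kampen diagrams (Sections 4 and 5). This lets us choose good lifts modulo any bounded set of relators (Section 6). Hyperbolic geometry then gives the result for G (Sections 7 and 8).

The summation over multiplicities in Lemma 8 follows Ollivier [O1]. Our moves resemble the word-replacement maps of [HS]. The local-to-global principle is applied to subgroups of random groups in [T2]. Section 8 is a minimal carrier graph argument in the spirit of [KW, BS].

### Quoted facts

Let X be the Cayley graph of G, **with edges of length 1/ℓ**. Write |xy| for its metric and (x|y)_p for the Gromov product. Lengths of words are not rescaled.

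**(F1)** (Gromov [G1], Ollivier [O1, O2].) There are κ and δ, independent of ℓ, such that a.a.s. every word w trivial in G has area at most κ|w|/ℓ, and X is δ-hyperbolic. A.a.s. the presentation is aspherical, so χ(G) = 1−m+N > 1 and G is not free.

We choose δ so that triangles are δ-thin in the tripod sense and the four-point inequality (x|z)_p ≥ min{(x|y)_p, (y|z)_p} − δ holds.

**(F2)** (Local-to-global principle and stability of quasigeodesics [CDP, Ch. 3].) Given δ and λ, there are M and σ with the following property. Suppose points x_0,…,x_s of a δ-hyperbolic geodesic space satisfy

$$|i-j|/\lambda-\lambda\le |x_ix_j|\le\lambda|i-j|\qquad\text{whenever }|i-j|\le M .$$

Then every geodesic [x_0,x_s] lies in the σ-neighbourhood of {x_i}, and x_0 ≠ x_s if s > M.

Throughout, m, d and n are fixed, ℓ is large, and ρ_* = q^{1−d} > √q.

## 2. A cogrowth gap

Let Γ_J be the pointed Stallings graph of J ≤ F. Its *nodes* are the base point and the vertices of degree at least three. They cut the graph into *arcs*. If J has rank at most n, there are at most 2n nodes and 3n arcs.

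For a finite graph Γ, let P_Γ(s) be the maximal number of reduced paths of length s+1 with a given first edge. This function is submultiplicative. So ρ(Γ) = lim P_Γ(s)^{1/s} = inf P_Γ(s)^{1/s} exists. It is the spectral radius of the non-backtracking matrix, and ρ(Γ_J) = ρ(J).

Call J *slow* if it has rank at most n and ρ(J) < ρ_*.

**Lemma 4.** (a) There is a finite set 𝒥 of finitely generated subgroups of F, each with growth rate at least ρ_* and base point of degree at least three, with the following property. Every subgroup of rank at most n that is not slow has a conjugate with a free factor in 𝒥.

(b) There are C and 1 ≤ ρ_1 < ρ_* such that, for every slow J, at most Cρ_1^s reduced paths of length s start at any vertex of Γ_J.

*Proof.* We claim that there is M such that every Γ = Γ_J of rank at most n satisfies one of the following:

1. Γ has a subgraph Λ with at most M edges and ρ(Λ) ≥ ρ_*.
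2. P_Γ(s) < ρ_*^s for some 1 ≤ s ≤ M.

Otherwise take a counterexample Γ_M for each M. Pass to a subsequence in which the pattern of nodes and arcs is constant, and each arc has either constant length or length tending to infinity. Let Λ be the union of the nodes and the arcs of constant length. Since 1 fails, ρ(Λ) < ρ_*. Choose ρ′ with max{1, ρ(Λ)} < ρ′ < ρ_*.

Fix s. For large M, a reduced path of length s+1 cannot cross a whole arc outside Λ. It is therefore determined by its first edge, its part in Λ, and the edge by which it leaves Λ. Hence P_{Γ_M}(s) ≤ C′ρ′^s for large M, with C′ independent of s. Taking s large gives 2, a contradiction.

In case 1 we have ρ(J) ≥ ρ_*. Replace Λ by the core of a component with the same growth rate, and base it at a vertex of degree at least three. The finitely many labelled graphs obtained in this way define 𝒥.

In case 2 we have ρ(J) < ρ_*. Since P_Γ(s) is an integer, P_Γ(s) ≤ ρ_1^s, where

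$$\rho_1=\max_{1\le j\le M}\big(\lceil\rho_*^j\rceil-1\big)^{1/j}<\rho_* .$$

Submultiplicativity now gives (b). ∎

## 3. Subgroups of large growth

**Lemma 5.** For each J ∈ 𝒥, a.a.s. π(J) ⊇ G⁺.

*Proof.* Put Λ = Γ_J and ρ = ρ(J), and let o be the base point. The graph Λ is connected, has no leaves and is not a cycle. So its non-backtracking matrix is irreducible.

Let p be the period of this matrix. Grade the oriented edges by ℤ/p so that the grade increases by one along reduced paths. At a vertex v of degree at least three, any two outgoing edges have a common predecessor. So they all have the same grade χ(v).

Some edge joins two such vertices v and v′, possibly equal. Indeed, otherwise P_Λ(2) ≤ q and ρ ≤ √q. Then χ(v′) = χ(v)+1 and χ(v) = χ(v′)+1, so p divides 2. By Perron–Frobenius there is c′ > 0 such that, for all large even s, at least c′ρ^s reduced loops of length s at o have any prescribed first and last edges.

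If ρ = ρ_*, then ρ < q, and we choose a reduced word y_0 that labels no path in Λ. If ρ > ρ_*, let y_0 be any letter. Let y be a fixed reduced word beginning with y_0, and consider ℓ ≡ |y| mod 2.

There are at least c″ρ^ℓ words h ∈ J for which the concatenation yh is cyclically reduced of length ℓ, with c″ > 0 independent of ℓ. Let W be the set of cyclic permutations of these words yh. Then |W| ≥ c″ρ^ℓ.

If ρ = ρ_*, then y cannot occur inside h, so it has at most 2|y| cyclic occurrences in yh. In that case |W| ≥ c″ℓρ^ℓ/(2|y|).

In both cases N|W|/q^ℓ → ∞. So a.a.s. some relator lies in W, and then π(y) ∈ π(J).

Now take y to be y_0 followed by two or three letters, according to the parity of ℓ. Apply the preceding argument to y and to the reduced form of yg, for each word g of length two. It follows that π(g) ∈ π(J). These elements generate G⁺. ∎

Since G⁺ is normal, Lemmas 4(a) and 5 prove Theorem 1(b).

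## 4. Relators have many distinct subwords

Fix θ with max{1/2, log_q ρ_1} < θ < 1−d, and put

$$c=(1-d-\theta)/3,\qquad t=\lfloor\sqrt\ell\rfloor .$$

The *dictionary* 𝒮(J) of a slow subgroup J is the set of labels of reduced paths of length t in Γ_J that meet a node. It is closed under inversion. By Lemma 4(b),

$$|\mathcal S(J)|\le 2n(t+1)C^2\rho_1^t\le q^{\theta t}.$$

The dictionary is determined by the pattern of nodes and arcs, the labels of arcs of length at most 2t, and the first and last t letters of the other arcs. So there are only e^{O(t)} dictionaries.

A *window* of a word is an interval of t consecutive positions. Its *label* is the subword it carries. For I ⊆ {1,…,N} and a dictionary 𝒮, consider the windows of the words R_i with i ∈ I. Put

$$W_{\mathcal S}(I)=\#\big\{\{v,v^{-1}\}: v\notin\mathcal S\text{ labels a window}\big\}+\theta\cdot\#\{\text{windows with label in }\mathcal S\}.$$

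**Lemma 6.** For each fixed K, a.a.s. W_𝒮(I) ≥ (θ+2c)ℓ|I| for all dictionaries 𝒮 and all I with |I| ≤ K.

*Proof.* Fix 𝒮 and 1 ≤ k ≤ K. We count the k-tuples of reduced words of length ℓ for which the quantity W is less than (θ+2c)ℓk.

Order the windows by word, and then from left to right. Give a window weight

- θ if its label is in 𝒮;
- 1 if its label is not in 𝒮 and has not appeared earlier, even up to inversion;
- 0 otherwise.

The total weight is W. So for some residue modulo t, the windows starting at that residue have total weight at most W/t. These *selected* windows are disjoint and cover all but at most 2t letters of each word.

Record the residue, the uncovered letters and the weights of the selected windows. For each selected window of weight 0, also record an earlier window with equal or inverse label, and the sign. The number of possible records is at most

$$t\,(2m)^{2tk}(2k\ell+2)^{k\ell/t}=e^{o(\ell)} .$$

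A selected window of weight 1 has at most 2q^t possible labels, and one of weight θ has at most q^{θt}.

The record and these labels determine the tuple from left to right. For a repeat with the same sign, each letter copies an earlier letter. For a repeat with the opposite sign, the two windows are disjoint, because their overlap would be a nonempty reduced word equal to its own inverse.

Since θ+2c = 1−d−c, there are at most q^{(1−d−c)ℓk+o(ℓ)} such tuples. There are at least q^ℓ/2 cyclically reduced words of length ℓ. A union bound over the at most q^{dℓk} sets I and the e^{O(t)} dictionaries gives probability at most q^{−cℓk+o(ℓ)}. ∎

## 5. Moves that reduce area

In Sections 5 and 6 we assume the conclusion of Lemma 6 and fix I with |I| ≤ K. **No constant in these two sections depends on K.**

Put G_I = F/⟨⟨R_i : i ∈ I⟩⟩. For g, u ∈ F that are equal in G_I, let A(g,u) be the area of gu⁻¹ over these relators. This function satisfies the triangle inequality.

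A *move* T is a window of some R_i with i ∈ I. Let v be its label. Let az be the cyclic permutation of R_i starting at this window, where a is the first letter of v. The move acts on a reduced word g as follows:

- replace the first letter a of every occurrence of v by z⁻¹;
- simultaneously replace the last letter a⁻¹ of every occurrence of v⁻¹ by z;
- freely reduce.

Distinct occurrences affect distinct letters, so Tg is well defined. It equals g in G_I. If o_T(g) is the number of occurrences of v^{±1} in g, then

$$A(Tg,g)\le o_T(g),\qquad |Tg|\le |g|+\ell\,o_T(g).\tag{1}$$

A *system* is a set 𝒯 of moves whose labels are distinct, even up to inversion. For a system,

$$\sum_{T\in\mathcal T}o_T(g)\le|g|.\tag{2}$$

**Lemma 7.** If J is slow and the label v of T is not in 𝒮(J), then T restricts to a homomorphism J → F.

*Proof.* Every path labelled v in Γ_J lies in the interior of an arc. Relabel the first edge of each such path by the word z⁻¹. This defines a homomorphism from J = π_1(Γ_J) to F.

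A reduced based loop crosses arcs completely. So its crossings of relabelled edges correspond exactly to the occurrences of v^{±1} in its label. The homomorphism is therefore T. ∎

**Lemma 8.** Let (g_j,u_j) be a finite list of pairs of reduced words with g_j = u_j in G_I. Put A = Σ_j A(g_j,u_j) and A_T = Σ_j A(Tg_j,Tu_j).

(a) For every system 𝒯, we have Σ_{T∈𝒯} max{A_T − A, 0} ≤ 2ℓA.

(b) For every dictionary 𝒮 there is a system 𝒯, with all labels outside 𝒮, such that Σ_{T∈𝒯} (A − A_T) ≥ cℓA.

*Proof.* Pairs with g_j = u_j contribute nothing, so discard them. For each remaining pair take a van Kampen diagram of minimal area whose boundary word is the concatenation g_j u_j⁻¹. Each face reads some R_i from a base corner in a specified direction.

A *face window* is a face together with a window of its relator. There are at most ℓA of them. An *outer window* is a window of some g_j or u_j.

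**Step 1: almost all windows are paired.** Call a vertex *special* if it has degree other than two, is the base vertex of a face, or is an endpoint of g_j.

Consider a diagram with k ≥ 1 faces. The relators are cyclically reduced and g_j, u_j are reduced, so only the two endpoints of g_j can be leaves. Euler's formula gives Σ(deg − 2) = 2k−2. Hence the vertices of degree at least three have total degree at most 6k. The other special vertices have total degree at most 2(k+2) ≤ 6k.

Altogether there are at most 12A corners at special vertices, and at most t windows pass through each. So all but at most 12tA of the face and outer windows trace a path with no special vertex in its interior. Call these windows *regular*.

Such a path has two sides, and each side is a regular window. We call these two windows *partners*. Partners have equal or inverse labels.

**Step 2: the effect of a move.** Let T have label v. Call an outer window with label v^{±1}

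- *good* if its partner is the window T of a face;
- *neutral* if its partner is an outer window;
- *bad* otherwise, including when it is not regular.

We claim that

$$A_T\le A-\operatorname{good}(T)+\operatorname{bad}(T).\tag{3}$$

Orient the path of such a window so that it reads v. The move affects the first edge of this path.

For a good window, delete that open edge and the adjacent open face. This collapse replaces a by z⁻¹ on the boundary. Different good windows use different faces, since a face has only one window T. So all these collapses can be performed.

Neutral windows come in pairs that affect the same edge, and this edge lies on no face. Replace it by a path labelled z⁻¹. This makes both substitutions without adding area.

Each remaining substitution costs at most one face. This proves (3).

A bad window is either not regular or is the partner of a face window. It is bad for at most one move of a system. So Σ_T bad(T) ≤ 12tA + ℓA ≤ 2ℓA, which proves (a).

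**Step 3: choice of the system.** Let μ_i be the number of faces reading R_i. For each pair {v,v⁻¹} outside 𝒮 that occurs in some R_i with i ∈ I, choose one window with label v^{±1} for which μ_i is as large as possible. These windows form 𝒯.

Divide the face windows into three classes:

- *leading* windows, which belong to 𝒯;
- *listed* windows, whose label is in 𝒮;
- *ordinary* windows, which are all the others.

Let their numbers be P, S and O. Then P+S+O ≤ ℓA.

Sum Lemma 6 over the sets {i ∈ I : μ_i ≥ h}, for h = 1, 2, …. A pair {v,v⁻¹} outside 𝒮 is counted as many times as the largest μ_i of a relator containing it. Therefore

$$P+\theta S\ge(\theta+2c)\ell A .$$

Since θ > 1/2, this gives P ≥ (P+O)/2 + 2cℓA. That is,

$$P-O\ge4c\ell A.\tag{4}$$

Two leading windows cannot be partners. If they were, they would be the same window of the same relator, in two different faces. Since v ≠ v⁻¹, these faces would be mirror images across their common path. They could then be cancelled, contradicting minimality.

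So the partner of a regular leading window is outer or ordinary. Let P′ and O′ count the leading and ordinary windows that have an outer partner. Then

$$P\le P'+(O-O')+12tA,\qquad \sum_T\operatorname{good}(T)=P',\qquad \sum_T\operatorname{bad}(T)\le O'+12tA .$$

By (3) and (4), Σ_T (A − A_T) ≥ P − O − 24tA ≥ cℓA for large ℓ. ∎

**Lemma 9.** Let J be slow. Let (g_j,u_j) be finitely many pairs with g_j ∈ J and g_j = u_j in G_I. Suppose that

$$\sum_j A(g_j,u_j)>\frac1{c\ell}\sum_j|u_j| .$$

Then some move T with label outside 𝒮(J) satisfies Σ_j A(Tg_j,u_j) < Σ_j A(g_j,u_j).

*Proof.* Take the system given by Lemma 8(b) for 𝒮(J). By (1), Σ_j A(Tg_j,u_j) ≤ A_T + Σ_j o_T(u_j). Using (2),

$$\sum_T\Big(\sum_jA(Tg_j,u_j)-A\Big)\le-c\ell A+\sum_j|u_j|<0 .$$

So some summand is negative. ∎

## 6. Lifting modulo a bounded set of relators

Let k ≤ n, and let b_1,…,b_k be a basis of F_k. Call a homomorphism from F_k to G or to G_I *slow* if all of its lifts to F have slow image. Write |·|_I for word length in G_I.

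**Proposition 10.** Let ψ: F_k → G_I be slow. Let w_1,…,w_s ∈ F_k, and let u_j ∈ F represent ψ(w_j). Then some lift φ of ψ satisfies

$$\sum_jA(\varphi(w_j),u_j)\le\frac1{c\ell}\sum_j|u_j| .$$

*Proof.* Choose φ minimizing the left side, and put J = φ(F_k). If the inequality fails, Lemma 9 gives a move T that decreases the left side. By Lemma 7, T∘φ is again a lift, a contradiction. ∎

**Proposition 11.** For each V ≥ 1 there is an integer L = L(V) ≥ V with the following property. Let ψ: F_k → G_I be slow, with Σ_j |ψ(b_j)|_I ≤ Vℓ. Then every w ∈ F_k is a product of at most L(|ψ(w)|_I/ℓ + 1) elements w′ satisfying |ψ(w′)|_I ≤ 3Lℓ.

*Proof.* A *state* consists of a lift φ, words u_j representing ψ(b_j), and a word u representing ψ(w). For a state put

$$E=\sum_jA(\varphi(b_j),u_j),\qquad U=\sum_j|u_j|,\qquad Z=\ell A(\varphi(w),u)+|u| .$$

Start with shortest words u_j and u. Put h = ⌊|u|/ℓ⌋+1 and ν = ⌈(V+1)/c⌉. Apply Proposition 10 to the list consisting of (w,u) and h copies of each (b_j,u_j). This gives a lift with hE + A(φ(w),u) ≤ hν. Thus we have a state with

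$$E\le\nu,\qquad U\le V\ell,\qquad Z\le(\nu+1)h\ell .$$

Consider any state with E > 0. Apply Lemma 8(b) to the pairs (φ(b_j),u_j) and the dictionary of φ(F_k). By Lemma 7, each move T of the resulting system gives a new state (Tφ, Tu_j, Tu). Call its values E_T, U_T and Z_T.

We have Σ_T (E − E_T) ≥ cℓE, and each term is at most E. So at least cℓ moves satisfy E_T < E. By (1), (2) and Lemma 8(a),

$$\sum_T\max\{U_T-U,0\}\le\ell U,\qquad \sum_T\max\{Z_T-Z,0\}\le2\ell Z .$$

Put β = 1 + 4/c. At most cℓ/4 moves have U_T > βU, and at most cℓ/2 have Z_T > βZ. So some move decreases E while multiplying U and Z by at most β.

After at most ν such steps, E = 0. With L = ⌈β^ν(ν+1)⌉ we then have

$$\sum_j|\varphi(b_j)|\le L\ell,\qquad Z\le Lh\ell .$$

The first inequality implies that every prefix of the reduced word φ(w) lies within Lℓ of φ(F_k) in F.

Take a minimal diagram for φ(w)u⁻¹. In the subgraph traced by φ(w), choose a simple path from its initial to its terminal vertex. An edge of this path that lies on no face separates these two vertices in the diagram, so u crosses it too. Hence the path has length at most Z ≤ Lhℓ.

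Cut the path into s pieces of length at most ℓ, where 1 ≤ s ≤ Lh. Each cut point represents in G_I the same element as some prefix of φ(w). So it is within Lℓ of ψ(w_i) for some w_i ∈ F_k. Take w_0 = 1 and w_s = w. The elements w_{i−1}⁻¹w_i are the required factors. ∎

## 7. Generators of length O(ℓ)

Call ψ: F_k → G *tight* if it is slow and all of its lifts are injective. Tightness is preserved by conjugation in G. It also passes to free factors, since a lift on a free factor extends to a lift on F_k. Every nontrivial homomorphism ℤ → G is tight.

**Proposition 12.** For each V ≥ 1 there is σ(V), independent of ℓ, such that a.a.s. the following holds. Let k ≤ n, let ψ: F_k → G be tight, and let x be a vertex of X. Suppose the distances from x to the points ψ(b_j)x sum to at most V. Then ψ is injective, and the orbit ψ(F_k)x is σ(V)-quasiconvex in X.

*Proof.* Choose constants in the following order. Take L from Proposition 11. Take M and σ from (F2) with λ = 3L. Put

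$$\alpha=(V+3L)/c,\qquad K=M(\alpha+6\kappa L).$$

Assume (F1), and the conclusion of Lemma 6 for this K.

After conjugating, we may assume x = 1. Fix a lift φ_0 with Σ|φ_0(b_j)| ≤ Vℓ. For any I it induces ψ_I: F_k → G_I. This homomorphism is slow, since its lifts are lifts of ψ.

Define

$$B=\{w\in F_k:\ |\psi_I(w)|_I\le3L\ell\ \text{ for some }I\text{ with }|I|\le\alpha\}.$$

This set is symmetric and contains the b_j. Let |·|_B be the associated word length on F_k.

*Claim 1. If |I| ≤ K and |ψ_I(w)|_I ≤ 3Lℓ, then w ∈ B.*

Let u represent ψ_I(w), with |u| ≤ 3Lℓ. Apply Proposition 10 to (w,u) and the pairs (b_j,φ_0(b_j)). We obtain a lift φ and diagrams of total area at most α. Let I′ index the relators used in them, so that |I′| ≤ α. In G_{I′} the maps φ and φ_0 agree on the generators, and φ(w) = u. Hence φ_0(w) = u in G_{I′}, and w ∈ B.

*Claim 2. If |w|_B ≤ M, there is I with |I| ≤ K such that |ψ_I(w)|_I equals the word length |ψ(w)|_G.*

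Modulo at most Mα relators, φ_0(w) equals a word of length at most 3LMℓ. By (F1), this word equals a shortest word for ψ(w) modulo at most 6κLM further relators. This proves the claim.

Let |w|_B ≤ M, and apply Proposition 11 with the set I from Claim 2. By Claim 1 all the resulting factors lie in B. Thus

$$|w|_B\le L\big(|\psi(w)|_G/\ell+1\big)\qquad\text{whenever }|w|_B\le M .$$

Also |ψ(w)|_G/ℓ ≤ 3L|w|_B for all w. So ψ maps every B-geodesic to a sequence satisfying the hypothesis of (F2). This proves that the orbit is σ-quasiconvex.

Finally suppose ψ(w) = 1. By (F2), |w|_B ≤ M. By Claim 2, ψ_I(w) = 1 for some I with |I| ≤ K. Proposition 10, applied to the single pair (w,1), gives a lift φ with φ(w) = 1. Since ψ is tight, w = 1. ∎

## 8. Generators of arbitrary length

**Proposition 13.** A.a.s. every tight homomorphism ψ: F_k → G with k ≤ n is injective and has quasiconvex image.

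*Proof.* **Constants.** Given V ≥ 1, put

$$\tau=\sigma(6n^2V)+3nV+3\delta,\qquad D=2\tau+3\delta .$$

Choose an integer s > max{D, σ(D)+τ+2δ}, and put V′ = 2τ+2s+4δ+1.

Let V_0 = 1 and V_{j+1} = (V_j)′ for 0 ≤ j ≤ 3n. We assume Proposition 12 for the finitely many values used in these definitions.

**A minimal carrier.** A *carrier* is a simplicial tree Y with a free cocompact F_k-action, together with a ψ-equivariant map f from its vertices to G. Extend f equivariantly over the edges by geodesics. The length of an edge is the length of its image.

Choose a carrier that minimizes the sum of the lengths of the edge orbits. The minimum exists because lengths are multiples of 1/ℓ. By removing leaves and suppressing vertices of degree two in the quotient, we may assume that there are at most 3n edge orbits.

Then for some V = V_j no edge has length in (V,V′]. Call an edge *short* if its length is at most V, and *long* otherwise. A *cluster* is a component of the union of the vertices and the short edges.

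The stabilizer H_C of a cluster C is a free factor of F_k. At any vertex of C it has a basis of total displacement at most 6n²V. Every vertex of C is joined to the H_C-orbit of that vertex by at most 3n short edges. So by Proposition 12, ψ is injective on H_C, and the image Q_C of the vertex set of C is (τ−δ)-quasiconvex.

Quasiconvex subgroups are undistorted, so f is a quasi-isometric embedding on each cluster. From now on we use the same letter for a vertex and its image.

We shall use *slides*. Remove one orbit of open edges. Reattach the initial end of such an edge, equivariantly, at any vertex in the same component of what remains. The result is again a carrier.

**(i)** *Let [x,y] be a long edge with x ∈ C. Then x is a nearest point of Q_C to every point of [x,y]. Moreover, (p|y)_x ≤ τ for all p ∈ Q_C.*

We can slide the end x to any vertex of C, so minimality gives the first assertion. The point of [x,y] at distance (p|y)_x from x is within δ of [x,p], and hence within τ of Q_C. This gives the second.

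**(ii)** *Let e = [x,y] and e′ = [x′,y′] be distinct long edges with x, x′ ∈ C. Let z ∈ e and z′ ∈ e′ be at distance s from x and x′ respectively. Then |zz′| > D.*

Suppose first that e and e′ lie in different orbits of oriented edges. Subdivide equivariantly at z and z′, which are vertices of X. Both edges are longer than 2s, so [x,z] and [x′,z′] lie in different orbits of unoriented edges. Slide the end x′ of [x′,z′] to z. Minimality gives |zz′| ≥ s > D.

Otherwise z′ = gz for some nontrivial g ∈ ψ(H_C). Suppose |zz′| ≤ D. By Proposition 12 in rank one, g has infinite order and ⟨g⟩z is σ(D)-quasiconvex.

For large i, the midpoint of [z,gⁱz] is within 2δ of [x,gⁱx], and so within τ+2δ of Q_C. It is also within σ(D) of ⟨g⟩z. By (i), every point of ⟨g⟩z is at distance s from Q_C. Hence s ≤ σ(D)+τ+2δ, a contradiction.

**(iii)** *For e and e′ as in (ii), we have (y|y′)_x ≤ s.*

Suppose not, and put Δ = |xx′|. By (i),

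$$(x'|y)_x\le\tau,\qquad (x'|y')_x=\Delta-(x|y')_{x'}\ge\Delta-\tau .$$

Since s > τ+δ, the four-point inequality gives Δ ≤ 2τ+δ ≤ s.

Let z″ ∈ [x,y′] be at distance s from x. Then |zz″| ≤ δ. Since s ≥ Δ, the point z″ is also within δ of a point of e′ whose distance from x′ differs from s by at most Δ. So |zz′| ≤ Δ+2δ ≤ D, contradicting (ii).

**Conclusion.** Consider a reduced path in Y through clusters C_0,…,C_p. Let x_i and y_i be its first and last vertices in C_i. Its long edges are [y_{i−1},x_i] for 1 ≤ i ≤ p. Put x_{p+1} = y_p.

For 1 ≤ i ≤ p, statement (i) gives

$$|x_{i-1}x_i|\ge|x_{i-1}y_{i-1}|+2s+4\delta+1,\qquad (x_{i-1}|y_{i-1})_{x_i}\ge V'-\tau>s+\delta.\tag{5}$$

We also have (y_{i−1}|x_{i+1})_{x_i} ≤ s, by (iii) when i < p and by (i) when i = p. The four-point inequality therefore gives

$$(x_{i-1}|x_{i+1})_{x_i}\le s+\delta .$$

By induction, (x_0|x_{i+1})_{x_i} ≤ s+2δ for 1 ≤ i ≤ p. The case i = 1 was just proved. For i ≥ 2, the previous case and (5) give

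$$(x_0|x_{i-1})_{x_i}=|x_{i-1}x_i|-(x_0|x_i)_{x_{i-1}}>s+2\delta ,$$

and the four-point inequality completes the step. Summing and using (5),

$$|x_0y_p|\ \ge\ \sum_{i=1}^{p+1}|x_{i-1}x_i|-p(2s+4\delta)\ \ge\ p+\sum_{i=0}^p|x_iy_i| .$$

There are finitely many orbits of clusters, and each cluster is quasi-isometrically embedded. So f is a quasi-isometric embedding of Y. It follows that ψ has quasiconvex image and finite, hence trivial, kernel. ∎

**Proof of Theorem 1.** Part (b) was proved in Section 3. For (a), let ψ be slow. Choose a lift φ whose image J has the least possible rank.

If φ′ is a lift of π|_J: J → G, then φ′φ is a lift of ψ. So φ′(J) is slow and has the same rank as J. Since J is Hopfian, φ′ is injective. Thus π|_J is tight. By Proposition 13, ψ(F_n) = π(J) is free and quasiconvex. ∎

## 9. Proofs of the corollaries

**Proof of Corollary 2.** The integer r is the least one with 2r−1 ≥ ρ_*, so 2 ≤ r ≤ m.

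The core graph of a subgroup of F of rank k ≥ 1 satisfies Σ(deg − 2) = 2k−2. So its degrees are at most 2k, and its growth rate is at most 2k−1. Theorem 1(a), with n = r−1, therefore shows that all (r−1)-generated subgroups of G are free and quasiconvex. Since G is not free, its rank is at least r.

The subgroup ⟨a_1,…,a_r⟩ of F has growth rate 2r−1 ≥ ρ_*. By Theorem 1(b) its image contains G⁺. The image also contains π(a_1), so it is all of G. ∎

**Proof of Corollary 3(a).** Since G is not free, every generating n-tuple has a lift whose image is not slow. Conjugating a generating tuple does not change its Nielsen class. So by Lemma 4 we may assume that the image of the lift has a free factor J ∈ 𝒥.

By Nielsen's theorem in the free group, the tuple is equivalent to one that begins with the image of a fixed basis of J. Since π(J) ⊇ G⁺, further Nielsen moves turn each remaining entry into 1 or π(a_1). There are therefore at most 2ⁿ|𝒥| classes. ∎

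**Proof of Corollary 3(b).** Thom [Th, Lemma 3.1 and §5] proves that every proper rank-two subgroup of F_2 has growth rate at most ρ_0, with equality for ⟨a_1², a_2⟩.

If d < d_*, then ρ_* > ρ_0. By Theorem 1, every generating pair of G lifts to a generating pair of F_2. It is therefore Nielsen equivalent to (a_1,a_2).

If d ≥ d_*, then (a_1², a_2) generates G, by Theorem 1(b) and because a_2 has odd length. Suppose this pair is Nielsen equivalent to (a_1,a_2). Nielsen moves preserve the commutator up to conjugacy and inversion. So γgγ⁻¹ = u in G for some γ, where g = [a_1², a_2] and u = [a_1,a_2]^{±1}.

By (F1), u ≠ 1 in G for large ℓ. By Proposition 12, the orbits ⟨u⟩·1 and ⟨u⟩γ are both σ(1)-quasiconvex. The midpoint argument of Section 8(ii) shows that they come within 2σ(1)+2δ of each other. After multiplying γ on the left by a power of u, we may thus assume that it has word length O(ℓ). By (F1), g and u are then conjugate in some G_I, with |I| bounded independently of ℓ. So Section 5 applies a.a.s.

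Among the F-conjugates g′ of g that equal u in G_I, choose one minimizing A(g′,u). The words g and u are cyclically reduced of lengths 6 and 4, so they are not conjugate in F. Hence A(g′,u) ≥ 1 > |u|/(cℓ). Lemma 9, with J = ⟨g′⟩, gives a move T with label outside 𝒮(J) and A(Tg′,u) < A(g′,u).

The graph Γ_J is a 6-cycle with a possibly empty stem. Since t > 6, the relabelling in Lemma 7 affects only the stem. So Tg′ is again an F-conjugate of g, contradicting minimality. ∎
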